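\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ew}{\varnothing}

\begin{document}

\title{The Capacity Region of the Two-Write Noisy Memory Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a memory whose cells are written twice through a noisy channel. The second encoder knows the content left by the first write, and the second decoder does not. The sum capacity of this memory has a single-letter formula, but its capacity region has remained open. For a family of such memories, we first prove a converse: any code that operates near a certain rate pair defines permutations of the cells that nearly satisfy a prescribed set of fixed-point conditions. We then show that this rate pair is achievable whenever the conditions can be met by involutions. Together with the undecidability of subgroup tests, these results imply that no algorithm approximates the capacity region to within any fixed number of bits. Consequently, the region has no single-letter characterization, and neither Heegard's inner bound nor any fixed multi-letter extension of it is tight in general.
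\end{abstract}

\noindent{\em Index terms:} Write-once memory, noisy memory, capacity region, Gel'fand--Pinsker coding, computability

\section{Introduction}

In a write-once memory \cite{RS,WWZK}, and more generally in a flash memory, the effect of writing on a cell depends on what the cell already holds. Each stored message therefore limits what can be stored afterwards. The capacity region describes the resulting tradeoff between the rates of successive writes. For noiseless memories, it was found by Heegard \cite{Heegard} in the binary case and by Fu and Vinck \cite{FV} for cells with an arbitrary acyclic transition graph.

Heegard \cite{Heegard} also introduced noisy memories and gave an inner bound on their capacity region. In this bound, each encoder treats the old content as an i.i.d.\ state and applies Gel'fand--Pinsker coding \cite{GP}. He showed that the bound is tight in several instances, and efficient codes for a noisy rewriting model were later given in \cite{EnGad}. Wang and Kim \cite{WK} studied the memory in which writing is noisy and the stored value is read exactly. They proved that the inner bound attains the sum capacity for any number of writes. For two writes,
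\begin{align}
C_{\rm sum}=\max_{p(x_1)p(u|y_1),\;x_2(u,y_1)}\big[I(X_1;Y_1)+I(U;Y_2)-I(U;Y_1)\big]. \label{sumcap}
\end{align}
For the capacity region they obtained outer bounds only. To our knowledge, the region has remained unknown even for two writes.

In this paper, we show that the capacity region of the two-write noisy memory cannot be computed, even to within a fixed number of bits. Hence it has no single-letter characterization, a notion whose purpose is to make a region computable \cite{Korner}. We associate a memory with each finite set of conditions on the fixed points of products of permutations. We first prove that a code operating near a certain rate pair yields permutations of the cells that nearly meet the conditions. Next, we give a scheme that achieves this rate pair when the conditions can be met. Finally, we apply the theorem of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV} and Bowen, Chapman and Vidick \cite{BCV} that no algorithm separates the two cases.

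Undecidability results are known for other communication problems, including finite-state channels \cite{EPG} and network coding \cite{Li}. Recently, uncomputability was shown for the quantum capacity \cite{Quantum} and for Gaussian networks \cite{Gauss}; the latter paper also reviews results of Peng on relay and one-sided interference channels. The work closest in method is \cite{Quantum}. It also starts from \cite{BCLV,BCV}, lets the positions of a block serve as the permuted points, and recovers a matching from a nearly optimal input. Here the sum capacity is computable by (\ref{sumcap}), and so are the two individual capacities. The difficulty must therefore be placed in the tradeoff between the writes. We do this through the noise of the first write, which is unknown to the first encoder and known to the second.

\section{System Model}

We write $[n]=\{1,\dots,n\}$ and take logarithms to base $2$.

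A noisy memory \cite{WK} consists of a finite input alphabet $\mathcal X$, a finite set $\mathcal Y$ of cell values, and transition probabilities $p(y|x,s)$, $s\in\mathcal Y$. When $x$ is written on a cell that holds $s$, the cell takes the value $y$ with probability $p(y|x,s)$, independently of the other cells. All $n$ cells start from a fixed blank value.

The messages $M_1$ and $M_2$ are independent and uniform, with rates $R_1$ and $R_2$. The first encoder writes $X_1^n(M_1)$, after which the cells hold $Y_1^n$. The second encoder writes $X_2^n(M_2,Y_1^n)$, after which the cells hold $Y_2^n$. Decoder $j$ estimates $M_j$ from $Y_j^n$ alone. The capacity region $\mathcal C$ is the closure of the set of rate pairs for which both average error probabilities can be made to vanish. In this model, Heegard's inner bound is the convex hull of the pairs that satisfy
\begin{align}
R_1\le I(X_1;Y_1),\qquad R_2\le I(U;Y_2)-I(U;Y_1) \label{heegard}
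\end{align}
for some distribution as in (\ref{sumcap}).

\subsection{Fixed-Point Systems}

A \emph{system} is a triple $\mathcal T=(\mathcal S,\mathcal U,\mathcal F)$. Here $\mathcal S$ is a nonempty finite set of letters. The set $\mathcal U$ is a finite set of words over $\mathcal S$ that contains all letters and is closed under taking prefixes; in particular, it contains the empty word $\ew$. Finally, $\mathcal F$ is a nonempty family of subsets of $\mathcal U$ that is closed under taking supersets.

An \emph{assignment} gives each letter $s$ a permutation $\sigma_s$ of one nonempty finite set. For $u=s_1\cdots s_l$, put $\sigma(u)=\sigma_{s_1}\circ\cdots\circ\sigma_{s_l}$. A point $i$ is \emph{good} if
\begin{align}
\sigma_s(i)\ne i\ \text{ for all } s\in\mathcal S,\qquad \{u\in\mathcal U:\sigma(u)i=i\}\in\mathcal F,
\end{align}
and \emph{bad} otherwise. The \emph{defect} $\delta(\mathcal T)$ is the infimum, over all assignments, of the fraction of bad points. The system is \emph{solvable} if this fraction can be made arbitrarily small by assignments in which every $\sigma_s$ is an involution without fixed points.

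\subsection{The Memory Associated with a System}

Fix a system $\mathcal T$, an integer $d\ge2$ and a positive multiple $L$ of $8$. Put
\begin{align}
m=d^2,\qquad r=d^3,\qquad k=mr=d^5 .
\end{align}
The memory $\mathcal M(\mathcal T,d,L)$ is defined as follows.

A cell has \emph{registers} $a_u$, $u\in\mathcal U$, and $b_s$, $s\in\mathcal S\cup\{\ew\}$, of $dL$ bits each. A \emph{rule} is an ordered pair $(P,Q)$ of sets of registers. The rules are
\begin{align}
&(\{b_s\},\{b_\ew\}) &&\text{for each } s\in\mathcal S, \label{rule1}\\
&(\{a_u,b_s\},\{a_v,b_\ew\}) &&\text{for each } u=vs\in\mathcal U \text{ with } s\in\mathcal S, \label{rule2}
\end{align}
together with the reverse $(Q,P)$ of each of these. We number them $(P_e,Q_e)$, $e\in[K]$. Note that $K\ge4$ and that there are at most $K$ registers.

For each $e\in[K]$, the cell also has a \emph{port} $e$, which holds $m$ \emph{items} of $eL$ bits each. A \emph{record} is a choice of values for all registers and items such that
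\begin{align}
\{u\in\mathcal U: a_u=a_\ew\}\in\mathcal F. \label{record}
\end{align}

\emph{First write}: The input to a blank cell is a record. The cell stores the record together with noise variables $Z_1,\dots,Z_K$. These are independent, and $Z_e$ takes each value in $[m]$ with probability $1/k$ and the value $0$ with probability $1-1/r$. If $Z_e=0$, port $e$ is \emph{idle}. If $Z_e=j\neq0$, the $j$th item of port $e$ is \emph{requested}. In that case, $N_e$ denotes this item followed by the registers in $P_e$. We regard $N_e$ as an element of the field $\mathbb F_e$ of size $2^{\ell_eL}$, where $\ell_e=e+d|P_e|$.

\emph{Second write}: The input consists, for each port $e$, of a command $c_e\in\{0,\dots,m\}$, a string $\Pi_e$ of $eL/8$ bits, and a word $\Lambda_e\in\mathbb F_e$. Let $C_e=c_e$ if the port is idle and $C_e=0$ otherwise. The cell draws independent uniform multipliers $\Xi_e\in\mathbb F_e$. Its new value consists of $(Z_e,C_e,\Xi_e)$ and
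\begin{align}
\begin{cases}
\Pi_e, & Z_e=0,\ C_e=0,\\
\text{the $j$th item of port $e$ and the registers in } Q_e, & Z_e=0,\ C_e=j\ne0,\\
\Pi_e \text{ and } T_e=\Lambda_e+\Xi_eN_e, & Z_e\ne0,
\end{cases} \label{second}
\end{align}
for all $e\in[K]$. The rest of the record is lost. In the second case of (\ref{second}), we say that the item is \emph{shown}.

Later writes leave the cell unchanged. Formally, $\mathcal X$ is the product of the two input sets above, and a cell ignores the component that it does not use. All transition probabilities are rational.

Thus a request offers the second encoder extra space $\Lambda_e$, which the decoder can read if it knows $N_e$. An idle port can show part of its record at the price of its string $\Pi_e$. A port with a request cannot show anything.

Let $W=m\sum_{e}e$ and $c_0=\sum_e(e/8+\ell_e/r)$. The rate pair of interest is
\begin{align}
R_1^*=(W/2+2d)L,\qquad R_2^*=(1-1/r)\,c_0L. \label{star}
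\end{align}

\section{Converse}

We begin by showing that rates close to (\ref{star}) force the defect to be small.

\begin{theorem}\label{thmconv}
There is an absolute integer constant $c$ with the following property. Let $L\ge(Kd)^c$. If a pair $(R_1,R_2)$ in the capacity region of $\mathcal M(\mathcal T,d,L)$ satisfies
\begin{align}
R_1+2kR_2\ge R_1^*+2kR_2^*-L, \label{hyp}
\end{align}
then $\delta(\mathcal T)\le K^c/d$.
\end{theorem}
\begin{IEEEproof}
See Section \ref{pfconv}.
\end{IEEEproof}

The proof applies the second encoder several times to the same records, with correlated copies of the noise. It shows that a typical item is shown in response to a request for one particular item in another cell. This defines a permutation of the cells for each rule, and the registers then tie these permutations together.

\section{Achievability}

In our scheme, the first encoder stores every item in two cells. The second encoder answers a request at one of them by showing the copy at the other.

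\begin{theorem}\label{thmach}
If $\mathcal T$ is solvable, then $(R_1^*,R_2^*)$ belongs to the capacity region of $\mathcal M(\mathcal T,d,L)$, for all $d$ and $L$.
\end{theorem}
\begin{IEEEproof}
See Section \ref{pfach}.
\end{IEEEproof}

\noindent{\bf Remark:} Serving unforeseen requests from copies held elsewhere is the principle behind batch codes \cite{Batch}. Here the requests are made by the noise.

\section{Uncomputability of the Capacity Region}

We use the following known result.

\begin{theorem}[\cite{BCLV,BCV}]\label{thmtests}
There is an algorithm that, given a Turing machine, outputs a finite set $\mathcal G$, a finite subset $\mathcal W$ of the free group on $\mathcal G$, a family $\mathcal D$ of subsets of $\mathcal W$, and a rational $\lambda_0>0$, with the following property. In an action of the free group on a finite set, say that a point \emph{fails} if the set of words of $\mathcal W$ that fix it is not in $\mathcal D$. If the machine halts, there are finite actions with an arbitrarily small fraction of failing points. Otherwise, this fraction is at least $\lambda_0$ in every finite action.
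\end{theorem}

This is the reduction in \cite[Section 7]{BCLV}, whose main ingredient (Theorem 7.4 there) is proved in \cite{BCV}. It is stated there for a subgroup test, which is a distribution over finitely many conditions of the above kind. The test has sofic value $1$ if the machine halts and at most $1-\lambda_0$ otherwise. We have taken the conjunction of the conditions that have positive probability.

\begin{lemma}\label{lemsys}
There is an algorithm that, given a Turing machine, outputs a system $\mathcal T$ and a rational $\lambda>0$ such that $\mathcal T$ is solvable if the machine halts, and $\delta(\mathcal T)\ge\lambda$ otherwise.
\end{lemma}
\begin{IEEEproof}
See Section \ref{pfsys}.
\end{IEEEproof}

Combining Lemma \ref{lemsys} with Theorems \ref{thmconv} and \ref{thmach} gives our main result.

\begin{theorem}\label{thmmain}
There is an algorithm that, given a Turing machine and a positive integer $\Delta$, outputs a noisy memory with rational transition probabilities and rational numbers $R_1^*,R_2^*>\Delta$ such that
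\begin{enumerate}
\item if the machine halts, then $(R_1^*,R_2^*)\in\mathcal C$;
\item if the machine does not halt, then $(R_1^*-\Delta,R_2^*-\Delta)\notin\mathcal C$.
\end{enumerate}
In particular, for no constant $\Delta$ is there an algorithm that, given a noisy memory, outputs a finite set of rational points within Hausdorff distance $\Delta$ of its two-write capacity region.
\end{theorem}
\begin{IEEEproof}
Take $\mathcal T$ and $\lambda$ from Lemma \ref{lemsys}. Choose an integer $d>\max\{1,K^c/\lambda\}$ and a multiple $L$ of $8$ with $L\ge\max\{(Kd)^c,(2k+1)\Delta\}$. Output $\mathcal M(\mathcal T,d,L)$ and the pair (\ref{star}), both of whose entries exceed $L$.

The first claim follows from Theorem \ref{thmach}. The pair in the second claim satisfies (\ref{hyp}). If it were in $\mathcal C$, Theorem \ref{thmconv} would give $\delta(\mathcal T)<\lambda$, so the machine would halt.

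For the last statement, apply the construction with $2\Delta$ in place of $\Delta$. An approximating set then contains a point that dominates $(R_1^*-\Delta,R_2^*-\Delta)$ exactly when the machine halts.
\end{IEEEproof}

By a \emph{single-letter characterization} we mean a description of the usual form. A rate pair belongs to the region if, for some joint distribution, finitely many prescribed non-strict rational linear inequalities between rates and entropies hold. The distribution is a prescribed product of copies of the transition law and freely chosen conditional distributions, on alphabets whose sizes are computable from the memory.

\begin{corollary}\label{cor}
The capacity region of the two-write noisy memory has no single-letter characterization. In particular, for every $l$ there is a memory for which the inner bound (\ref{heegard}), applied to blocks of $l$ cells, is strictly smaller than $\mathcal C$.
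\end{corollary}
\begin{IEEEproof}
A rational pair lies outside a region of the above form exactly when the smallest slack in the inequalities has a negative maximum over the compact set of distributions. A search over finer and finer grids eventually confirms this. Applying the search to $(R_1^*-\Delta,R_2^*-\Delta)$ in Theorem \ref{thmmain}, we could enumerate the machines that do not halt, which is impossible. With time sharing and the standard cardinality bounds, the $l$-letter version of (\ref{heegard}) has the above form.
\end{IEEEproof}

\noindent{\bf Remark:} The same conclusions hold for every number $t\ge2$ of writes, because the $t$-write region of $\mathcal M(\mathcal T,d,L)$ is $\mathcal C\times\{0\}^{t-2}$. For $t=1$, the problem is ordinary channel coding.

\section{Discussion}

Noise in the first write is necessary for Corollary \ref{cor}. When the first write is noiseless, the first encoder chooses the state sequence of the second write. The memory is then a cognitive Z-interference channel whose non-cognitive link is noiseless, and Liu, Mari\'c, Goldsmith and Shamai \cite[Theorem 3]{LMGS} give a single-letter capacity region for that channel. The optimal first codebook there is a superposition code whose cloud centers are decoded by the second decoder.

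Our memories depart only slightly from that case. The record is stored without error, and the noise $Z$ is independent of the record and is known to both the second encoder and the second decoder. However, the second encoder may let its action on one cell depend on the noise in other cells. The first encoder benefits from arranging redundancy among the cells in advance, and Theorem \ref{thmmain} shows that the value of the best arrangement cannot be computed.

The theorem concerns a family of memories with large alphabets. It does not exhibit one memory whose region is uncomputable, and it does not rule out formulas for special classes, such as binary cells. The weight $2k$ in (\ref{hyp}) also grows with the instance. We do not know whether the maximum of $R_1+\mu R_2$ is computable for a fixed $\mu>1$.

\section{Proofs}

\subsection{Proof of Theorem \ref{thmconv}}\label{pfconv}

In this proof, $O(x)$ denotes a quantity bounded in absolute value by $K^{c'}x$ for an absolute constant $c'$. Fix a code of large length $n$ from a sequence that achieves $(R_1,R_2)$.

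From now on, a port is a pair $p=(i,e)\in[n]\times[K]$, and an item is a triple $g=(i,e,j)=(p,j)$. The \emph{weight} of this item is $w(g)=e$. For a set $S$ of items, $w(S)$ is the total weight and $X_S$ is the content. The weight of all items is $nW$. Let $X$ be the array of the $n$ records, let $D$ be the array of all registers, and let $\Theta=(X,M_2)$.

Let $Z,C,\Xi,\Pi,T,N$ be the arrays of the corresponding variables, where $\Pi$ includes only the strings that are stored. Let $G$ be everything stored in the second case of (\ref{second}). Then $Y_2^n=(Z,C,\Xi,G,\Pi,T)$, and $C=\phi(\Theta,Z)$ for a function $\phi$ determined by the code. Define
\begin{align}
\gamma=\frac1n\,\E\, w(\text{shown items}),\qquad \rho=\frac1{nL}H(N|G,Z,C,M_2).
\end{align}

\emph{Step 1: Bounding the rates.}

Let $\Lambda',N'$ be random elements of a finite field $\mathbb F$, let $\Xi'$ be uniform on $\mathbb F$ and independent of them, and put $T'=\Lambda'+\Xi'N'$. We use the collision argument for universal hashing \cite{BBCM}. Two values of $(\Lambda',N')$ that differ in $N'$ give the same $T'$ with probability $1/|\mathbb F|$. Hence, given $(\Lambda',N')$, the mean of $p(T'|\Xi')$ is at most $p(N')+1/|\mathbb F|$. Two applications of Jensen's inequality give
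\begin{align}
H(T'|\Xi')\ge H(N')-\E\log\Big(1+\frac1{|\mathbb F|\,p(N')}\Big)\ge H(N')-1. \label{hash}
\end{align}

Number the ports from $1$ to $Kn$, and take $T_p,N_p$ to be constant at idle ports. Let $V_0=(Z,C,\Xi,G)$ and $V_p=(M_2,V_0,T_1^{p-1},N_{p+1}^{Kn})$. The telescoping identity of K\"orner and Marton \cite{KM} gives
\begin{align}
H(T|M_2,V_0)-H(N|M_2,V_0)=\sum_{p}\big[H(T_p|V_p)-H(N_p|V_p)\big]\ge-Kn. \label{tele}
\end{align}
The inequality follows from (\ref{hash}), since $\Xi_p$ is independent of $\Lambda_p$, $N_p$ and the other components of $V_p$ taken together. Therefore
\begin{align}
I(M_2;Y_2^n)&\le I(M_2;V_0)+H(\Pi,T|V_0)-H(T|M_2,V_0)\nonumber\\
&\le Kmn+nL(c_0-\gamma/8)-nL\rho+Kn. \label{r2}
\end{align}
For the first term in (\ref{r2}), $V_0$ is a function of $(X,Z,\Xi,C)$ and $M_2$ is independent of $(X,Z,\Xi)$, so $I(M_2;V_0)\le H(C)\le Kmn$. The second term is the expected length of $(\Pi,T)$. The remaining terms come from (\ref{tele}).

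By Fano's inequality, $nR_1\le H(X)+o(n)$ and $nR_2\le I(M_2;Y_2^n)+o(n)$. From (\ref{star}),
\begin{align}
\frac{R_1^*+2kR_2^*}{L}=\frac W4+2d+2kc_0-\frac2d\sum_e\ell_e,
\end{align}
and the last term is $O(1)$. For $c$ large enough, $2kK(m+1)\le L$. Thus (\ref{hyp}) and (\ref{r2}) yield
\begin{align}
\frac{H(X)}{nL}-\frac{k\gamma}4-2k\rho\ \ge\ \frac W4+2d-O(1). \label{main}
\end{align}

\emph{Step 2: Trials and conditioning.}

A \emph{trial} is a random array $Z'$ that has the law of $Z$ and is independent of $\Theta$. It determines commands $C'=\phi(\Theta,Z')$, and hence $N'$ and $G'$. Different trials use the same $\Theta$. Their joint law is unrestricted and may depend on $\Theta$.

Below we introduce $O(k)$ trials and $O(1)$ random sets of cells or items. Let $\Omega$ be the list of all these sets and of the arrays $Z',C'$ of all these trials. None of them is defined in terms of $\Omega$. Each entry takes at most $2^{Kmn}$ values, so $H(\Omega)\le nL$ for $c$ large enough. Put
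\begin{align}
h(\cdot\,|\,\cdot)=\frac1{nL}H(\cdot\,|\,\cdot\,,\Omega,M_2).
\end{align}
We use three properties of $h$.
\begin{enumerate}
\item Since $X$ is independent of $M_2$, we have $h(X)\ge H(X)/(nL)-1$.
\item If the location of a part of $X$ is determined by $\Omega$, then its entropy $h$ is at most its expected length in bits divided by $nL$.
\item In every trial, $h(N'|G')\le\rho$, because $(\Theta,Z')$ has the law of $(\Theta,Z)$.
\end{enumerate}

\emph{Step 3: Requesting every item once.}

For each port, draw a uniform permutation $\pi_p$ of $[k]$, independently of each other and of $\Theta$. For $t\in[k]$, let $Z^t_p=\pi_p(t)$ if $\pi_p(t)\le m$, and $Z_p^t=0$ otherwise. These are $k$ trials, and every item is requested in exactly one of them. Let $B_g$ be the number of these trials in which $g$ is shown, and put
\begin{align}
\beta=\frac1n\sum_g\E|B_g-1|.
\end{align}
Let $E$ be the set of items that are shown in some trial before the one in which they are requested.

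An item is never shown and requested in the same trial. Hence an item shown in trial $t$ is in $E$ or was requested earlier, and $G^t$ is determined by $\Omega,D,X_E,N^1,\dots,N^{t-1}$. Since $N^1,\dots,N^k$ contain all items, the chain rule gives
\begin{align}
h(X)\le h(D)+h(X_E|D)+k\rho. \label{cover}
\end{align}

We compute the size of $E$ by a random-order argument, as in \cite{Radha}. Given $\Theta$, the trials are exchangeable. The request of $g$ is therefore equally likely to have any rank among the $B_g+1$ trials that involve $g$, and
\begin{align}
\Pr[g\in E|\Theta]=\E\Big[\frac{B_g}{B_g+1}\,\Big|\,\Theta\Big]. \label{early}
\end{align}
For every integer $B\ge0$,
\begin{align}
\frac{1-|B-1|}2\ \le\ \frac B{B+1}\ =\ \frac{B+1}4-\frac{(B-1)^2}{4(B+1)}\ \le\ \frac{B+1}4-\frac{|B-1|}{12}. \label{elem}
\end{align}
As $\sum_gw(g)\E B_g=kn\gamma$, we obtain $\E w(E)/n\le W/4+k\gamma/4-\beta/12$.

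Let $\xi=\E w(E)/n-h(X_E|D)$, which is nonnegative. Substituting in (\ref{cover}) and comparing with (\ref{main}), we find
\begin{align}
2d+\beta/12+\xi+k\rho\le h(D)+O(1).
\end{align}
Since $h(D)\le Kd$, it follows that
\begin{align}
h(D)\ge2d-O(1),\qquad \beta=O(d),\qquad \xi=O(d),\qquad k\rho=O(d). \label{tight}
\end{align}

\emph{Step 4: Each item follows one request.}

The next lemma is a sparse analogue of the Friedgut--Kalai--Naor theorem \cite{FKN}. It is proved in Section \ref{pfdict}.

\begin{lemma}\label{lemdict}
Let $f$ be a $\{0,1\}$-valued function of the noise array that vanishes whenever a given port $p_0$ is not idle. For the trials of Step 3, let $\epsilon=\E\big|\sum_{t}f(Z^t)-1\big|$. Then there is an item $(p,j)$ with $p\ne p_0$ such that
\begin{align}
\Pr\big[f(Z)\ne 1\{Z_p=j\}\big]\le \frac{c_1}{k}\Big(\epsilon+\frac1k\Big),
\end{align}
where $c_1$ is an absolute constant.
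\end{lemma}

For each value of $\Theta$ and each item $g$, apply the lemma to the indicator that $g$ is shown. This gives an item $\psi(g)$ at a different port, where $\psi$ depends only on $\Theta$. We call $g$ a \emph{follower} of $\psi(g)$.

An item $g$ is \emph{exceptional} in a trial if it is shown although $\psi(g)$ is not requested. In any trial,
\begin{align}
\E[\text{number of exceptional items}]\le\frac{c_1}k\Big(n\beta+\frac{Kmn}k\Big)=O(nd/k). \label{exc}
\end{align}

\emph{Step 5: Most items have a single follower, of the same weight.}

Let $S=\{g:w(\psi^{-1}(g))<w(g)\}$ and $S'=S\cap E$. For each port $p$, let $\chi_p$ be a permutation of $[k]$ that acts as one cycle on
\begin{align}
\{j:(p,j)\in S'\}\cup\{m+1,\dots,k\}
\end{align}
and fixes all other values. Draw fresh independent variables $\zeta_p$, uniform on $[k]$. For $t\in[k]$, give port $p$ the noise value $\chi_p^t(\zeta_p)$, where values above $m$ are read as $0$. Given $(\Theta,S')$, each of these $k$ arrays has the law of $Z$, so each is a trial.

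An item $(p,j)\in S'$ is requested in one of these trials unless $\zeta_p\le m$. The expected number of items of $S'$ that are missed is thus at most $Kmn\cdot m/k=O(n)$.

An item $g$ that is shown in one of these trials is of one of three kinds. It is exceptional in that trial, or it lies in $\psi^{-1}(S')$, or $\psi(g)=(p,\zeta_p)$ for some $p$. By (\ref{exc}), the expected number of the first kind is $O(nd)$. The expected number of the third kind is $Kmn/k$. Hence
\begin{align}
h(X_{S'}|D)&\le\frac1n\E w(\psi^{-1}(S'))+k\rho+O(d)\nonumber\\
&\le\frac1n\E\big[w(S')-|S'|\big]+O(d), \label{upperS}
\end{align}
where (\ref{upperS}) uses (\ref{tight}) and the fact that weights are integers. On the other hand,
\begin{align}
h(X_{S'}|D)\ge h(X_E|D)-\frac1n\E w(E\setminus S')=\frac1n\E w(S')-\xi.
\end{align}
Therefore $\E|S'|=O(nd)$. Since $S$ depends only on $\Theta$, (\ref{early}) and the first inequality in (\ref{elem}) give
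\begin{align}
\E|S|\le2\E|S'|+n\beta=O(nd).
\end{align}

Call an item \emph{regular} if it has exactly one follower and this follower has the same weight. The integers $w(\psi^{-1}(g))-w(g)$ sum to zero, are at least $-K$, and are negative only on $S$. So at most $(K+1)|S|$ of them are nonzero. Items without followers lie in $S$, and the average number of followers is one, so at most $|S|$ items have two or more followers. We conclude that
\begin{align}
\E[\text{number of irregular items}]=O(nd). \label{irr}
\end{align}
The total number of followers of irregular items equals the number of irregular items, so it obeys the same bound.

\emph{Step 6: Maps between cells.}

Draw fresh independent variables $J_p$, uniform on $[m]$. If the item $(i,e,J_{(i,e)})$ is regular, let $\sigma_e(i)$ be the cell of its follower. Otherwise let $\sigma_e(i)=i+1$ modulo $n$. The follower of a regular item has the same weight $e$ and lies at a different port, so it lies at port $e$ of another cell. Thus $\sigma_e(i)\neq i$ for all $i$.

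Write $D[A,P]$ for the registers $P$ of the cells in $A$. We claim that, for every rule $e$ and every set of cells $A$ that is a function of $(\Theta,J)$,
\begin{align}
h\big(D[A,P_e]\ \big|\ D[\sigma_e(A),Q_e]\big)=O(1). \label{local}
\end{align}

To see this, draw fresh independent phases $\Phi_p$, uniform modulo $r$. For $t\in[r]$, give port $p$ the noise value $J_p$ if
\begin{align}
\Phi_p+t\cdot1\{p\in A\times\{e\}\}\equiv0 \pmod r,
\end{align}
and the value $0$ otherwise. For fixed $t$ and given $(\Theta,J)$, these events are independent and have probability $1/r$ each. So we have $r$ trials. Every port in $A\times\{e\}$ has a request in one of them, and therefore the arrays $N'$ of these trials contain $D[A,P_e]$.

An item shown in one of these trials is of at least one of the following kinds.
\begin{enumerate}
\item It is exceptional in that trial. By (\ref{exc}), the expected number of these is $O(rnd/k)=O(n/d)$.
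\item It follows an irregular item of the form $(p,J_p)$. By (\ref{irr}) and the independence of $J$ and $\Theta$, the expected number is $O(nd/m)=O(n/d)$.
\item It follows an item $(p,J_p)$ with $\Phi_p=0$. The expected number is $Kmn/k=O(n/d)$.
\item It follows a regular item $(p,J_p)$ with $p\in A\times\{e\}$. There are at most $n$ of these.
\end{enumerate}
An item of the first three kinds occupies at most $(K+2d)L$ bits together with the registers that accompany it. The items of the fourth kind occupy at most $KnL$ bits in total, and the registers that accompany them belong to $D[\sigma_e(A),Q_e]$. Given these registers, the arrays $G'$ of the $r$ trials therefore have joint entropy $h=O(1)$. Passing from the arrays $G'$ to the arrays $N'$ adds at most $r\rho=O(1)$. This proves (\ref{local}).

\emph{Step 7: The maps give a nearly perfect assignment.}

Write $\Gamma\preceq\Gamma'$ if $h(\Gamma|\Gamma')=O(1)$. The errors add when such relations are chained, and we chain only polynomially many in $K$. Write $a_u[A]$ and $b_s[A]$ for a register in the cells of $A$, and omit $A$ when $A=[n]$.

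Apply (\ref{local}) with $A=[n]$ to all rules. As the rules come in reversed pairs, each of $b_s$ and $b_\ew$ determines the other in the sense of $\preceq$. The same then holds for $(a_{vs},b_\ew)$ and $(a_v,b_\ew)$. Since $\mathcal U$ is closed under prefixes, $D\preceq(a_u,b_s)$ for all $u\in\mathcal U$ and $s\in\mathcal S\cup\{\ew\}$. By (\ref{tight}), $h(a_u,b_s)\ge2d-O(1)$, while the largest possible value is $2d$. Hence, for sets $A,A'$ determined by $\Omega$,
\begin{align}
h\big(a_u[A],b_s[A']\big)\ge\frac dn\,\E\big(|A|+|A'|\big)-O(1). \label{unif}
\end{align}
Any three random variables satisfy $H(\Gamma)\le H(\Gamma|\Gamma_1)+H(\Gamma|\Gamma_2)+I(\Gamma_1;\Gamma_2)$. So (\ref{unif}) has the following consequence. If $\Gamma_1$ and $\Gamma_2$ are disjoint parts of one pair $(a_u,b_s)$, located by $\Omega$, then
\begin{align}
\Gamma\preceq\Gamma_1\ \text{ and }\ \Gamma\preceq\Gamma_2\quad\Longrightarrow\quad h(\Gamma)=O(1). \label{disj}
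\end{align}

First, we turn the maps $\sigma_e$ into permutations. By (\ref{unif}) and (\ref{local}),
\begin{align}
d|P_e|-O(1)\le h\big(D[[n],P_e]\big)\le\frac{d|Q_e|}n\,\E|\sigma_e([n])|+O(1).
\end{align}
As $|P_e|=|Q_e|$, the image of $\sigma_e$ misses $O(n/d)$ cells on average. We change $\sigma_e$ at that many cells, by a fixed procedure, so that it becomes a permutation, and we keep its name. The registers of $O(n/d)$ cells contribute $O(1)$ to $h$, so (\ref{local}) remains true. The new $\sigma_e$ has $O(n/d)$ fixed points on average.

For a letter $s$, let $\sigma_s$ be the permutation of the rule (\ref{rule1}). This is a random assignment on $[n]$. We will use the following fact twice. Any set of points moved by a permutation $\pi$ has a subset $A$, of at least a third of its size, with $\pi(A)\cap A=\emptyset$. It is obtained by properly coloring the nontrivial cycles of $\pi$ with three colors.

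Next, let $e$ be the rule (\ref{rule2}) for $u=vs$. Apply the fact to $\pi=\sigma_s^{-1}\sigma_e$ and the set of all points that it moves. Then $\sigma_e(A)$ and $\sigma_s(A)$ are disjoint. By (\ref{local}),
\begin{align}
b_s[A]\preceq b_\ew[\sigma_s(A)],\qquad b_s[A]\preceq\big(a_v[\sigma_e(A)],b_\ew[\sigma_e(A)]\big).
\end{align}
Now (\ref{disj}) gives $h(b_s[A])=O(1)$, and (\ref{unif}) gives $\E|A|=O(n/d)$. Thus $\sigma_e$ and $\sigma_s$ differ at $O(n/d)$ cells on average. It follows from (\ref{local}) that $a_{vs}[A]\preceq(a_v[\sigma_s(A)],b_\ew)$ for any set $A$ that is a function of $(\Theta,J)$. Removing the letters of $u$ one at a time, we get
\begin{align}
a_u[A]\preceq\big(a_\ew[\sigma(u)A],\,b_\ew\big). \label{word}
\end{align}

Finally, fix $u\in\mathcal U$. Apply the fact to $\pi=\sigma(u)$ and the set of cells that are moved by $\sigma(u)$ and whose record has $a_u=a_\ew$. On the resulting set $A$ we have $a_u[A]=a_\ew[A]$, and $a_\ew[A]$ is disjoint from the right side of (\ref{word}). By (\ref{disj}) and (\ref{unif}), $\E|A|=O(n/d)$.

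Hence, for all but $O(n/d)$ cells $i$ on average, no $\sigma_s$ fixes $i$, and every word $u$ with $a_u=a_\ew$ in cell $i$ satisfies $\sigma(u)i=i$. Such a cell is good, by (\ref{record}) and because $\mathcal F$ is closed under supersets. Some realization of the assignment therefore has a fraction $O(1/d)$ of bad points. This gives $\delta(\mathcal T)\le K^c/d$ for a large enough absolute constant $c$.

\subsection{Proof of Lemma \ref{lemdict}}\label{pfdict}

In this subsection, the constants in $O(\cdot)$ are absolute. Regard $f$ as a function on $[k]^{Kn}$ with the uniform measure, reading values above $m$ as $0$. Let $\pi(t)=(\pi_p(t))_p$, and put
\begin{align}
B=\sum_tf(\pi(t)),\qquad \mu=\E f,\qquad \eta=\epsilon+1/k.
\end{align}
Then $|k\mu-1|\le\epsilon$. For any item, the probability in the lemma is at most $\mu+1/k\le(2+\epsilon)/k$. We may therefore assume that $\eta$ is smaller than a suitable absolute constant. In particular, $1/2\le k\mu\le2$.

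Let $f=\sum_{l\ge0}f_l$ be the orthogonal (Efron--Stein) decomposition of $f$ by degree \cite[Section 8.3]{OD}. We have $f_0=\mu$ and $\sum_l\E f_l^2=\mu$. If each $z'_p$ is drawn independently and uniformly from $[k]\setminus\{z_p\}$, then
\begin{align}
\E[f_l(z')|z]=\Big(\frac{-1}{k-1}\Big)^lf_l(z). \label{eig}
\end{align}
Let $B'=\sum_{t\ge2}f(\pi(t))$ and $\kappa(z)=\E[B'|\pi(1)=z]$. By (\ref{eig}),
\begin{align}
\kappa=(k-1)\mu-f_1+f_*,\qquad \E f_*^2\le\frac\mu{(k-1)^2}, \label{kappa}
\end{align}
where $f_*$ collects the terms of degree at least two.

Given $\pi(1)=z$, the arrays $\pi(2),\dots,\pi(k)$ have the same structure with $k-1$ values per port, and $f$ has mean $\mu'=\kappa(z)/(k-1)$ on each of them. By (\ref{eig}) with $k-1$ in place of $k$,
\begin{align}
\E[f(\pi(2))f(\pi(3))|\pi(1)=z]\le\mu'^2+\frac{\mu'}{(k-2)^2}.
\end{align}
It follows that $\E[B'^2|\pi(1)=z]\le\kappa^2+2\kappa$. The Cauchy--Schwarz inequality then gives $\Pr[B'\ge1|\pi(1)=z]\ge\kappa/(\kappa+2)$.

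Let $\E_1$ denote expectation over $z$ conditioned on $f(z)=1$. By exchangeability,
\begin{align}
k\mu\,\E_1\frac\kappa{\kappa+2}\le k\,\E\big[f(\pi(1))1\{B'\ge1\}\big]=\E\big[B\,1\{B\ge2\}\big]\le2\epsilon.
\end{align}
Since $\min\{\kappa,2\}\le4\kappa/(\kappa+2)$, we have $\E_1\min\{\kappa,2\}\le16\epsilon$. Since $(k-1)\mu\le2$, (\ref{kappa}) gives
\begin{align}
|f_1|\ge(k-1)\mu-\min\{\kappa,2\}-|f_*|,\qquad \E_1|f_*|\le\frac1{k-1}.
\end{align}
Hence $\E_1|f_1|\ge1-O(\eta)$, and Jensen's inequality yields
\begin{align}
\E f_1^4\ge\mu\,\E_1f_1^4\ge\mu(1-O(\eta)). \label{low4}
\end{align}

On the other hand, $f_1(z)=\sum_pq_p(z_p)$ with $q_p(j)=\E[f|z_p=j]-\mu$. The summands are independent with mean zero, and their variances sum to at most $\mu$. Thus
\begin{align}
\E f_1^4\le\mu\max_{p,j}q_p(j)^2+3\mu^2. \label{up4}
\end{align}
By (\ref{low4}) and (\ref{up4}), $|q_p(j)|\ge1-O(\eta)$ for some $(p,j)$. As $q_p(j)\ge-\mu$, this means that $\E[f|z_p=j]\ge1-O(\eta)$.

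If $j>m$, the same bound would hold for all $k-m\ge k/2$ values above $m$, which contradicts $\mu\le2/k$. So $j\le m$, and then $p\ne p_0$ by the assumption on $f$. Finally,
\begin{align}
\Pr\big[f\ne1\{z_p=j\}\big]=\mu+\frac1k-\frac2k\,\E[f|z_p=j]=\frac{O(\eta)}k.
\end{align}

\subsection{Proof of Theorem \ref{thmach}}\label{pfach}

Fix $\epsilon>0$. Take an assignment on $[n_0]$ by involutions without fixed points, with at most $\epsilon n_0$ bad points. Each rule $e$ involves one letter $s$, as in (\ref{rule1}) and (\ref{rule2}), and we put $\sigma_e=\sigma_s$. Divide the memory into blocks of $n_0$ cells and treat all blocks alike.

\emph{First write}: For every $e$, every $j$ and every pair $\{i,\sigma_e(i)\}$, choose freely one common value for the items $(i,e,j)$ and $(\sigma_e(i),e,j)$. Choose the registers $b_\ew(i)$ freely. Set $a_\ew=0$ in the cells $\sigma(u)i$ with $i$ bad and $u\in\mathcal U$, and choose $a_\ew$ freely elsewhere. Then put
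\begin{align}
b_s(i)=b_\ew(\sigma_s(i)),\qquad a_u(i)=a_\ew(\sigma(u)i). \label{copies}
\end{align}
In a good cell, the set in (\ref{record}) contains all words that fix the cell. In a bad cell, it equals $\mathcal U$. In both cases it belongs to $\mathcal F$, so the records are valid. The free choices are read without error, and they carry at least $R_1^*-\epsilon|\mathcal U|dL$ bits per cell.

\emph{Second write}: The encoder gives port $(i,e)$ the command $Z_{(\sigma_e(i),e)}$. By (\ref{copies}) and because $\sigma_e$ is an involution, the registers $P_e$ of cell $i$ equal the registers $Q_e$ of cell $\sigma_e(i)$. Suppose that port $p=(i,e)$ has a request and that port $(\sigma_e(i),e)$ is idle. Then the latter shows exactly $N_p$, and the decoder recovers $\Lambda_p=T_p-\Xi_pN_p$. Since $\sigma_e(i)\ne i$, this event has probability $(1/r)(1-1/r)$. The string $\Pi_p$ is stored unless port $p$ shows an item, which has probability at most $1/r$.

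The encoder and the decoder both know $Z$, so both know which words and strings are usable. The encoder fills them in order with the bits of $M_2$. The expected number of usable bits per cell is at least
\begin{align}
\Big(1-\frac1r\Big)\sum_e\Big(\frac e8+\frac{\ell_e}r\Big)L=R_2^*.
\end{align}
By the law of large numbers over the blocks, every rate below $R_2^*$ is achieved. Letting $\epsilon\to0$ completes the proof.

\subsection{Proof of Lemma \ref{lemsys}}\label{pfsys}

Take $\mathcal G,\mathcal W,\mathcal D,\lambda_0$ from Theorem \ref{thmtests}. We may assume that $\mathcal G$ is nonempty. The letters of $\mathcal T$ are $x'$ and $x''$ for each $x\in\mathcal G$, and $\tau_{\omega,1},\tau_{\omega,2},\tau_{\omega,3}$ for each $\omega\in\mathcal W$. Let $\tilde\omega$ be obtained from $\omega$ by replacing each $x$ with $x'x''$ and each $x^{-1}$ with $x''x'$. Let $\mathcal U$ consist of all letters and all prefixes of the words $x'x''x''x'$, $\tilde\omega$ and $\tau_{\omega,j}\tilde\omega$.

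The family $\mathcal F$ consists of $\mathcal U$ and of every set $F\subseteq\mathcal U$ for which there is a set $\mathcal W_0\in\mathcal D$ such that
\begin{enumerate}
\item $x'x''x''x'\in F$ for all $x\in\mathcal G$;
\item $\tilde\omega\in F$ for all $\omega\in\mathcal W_0$;
\item for each $\omega\in\mathcal W\setminus\mathcal W_0$, there is a $j$ with $\tau_{\omega,j}\tilde\omega\in F$.
\end{enumerate}
This family is closed under supersets.

Suppose that the machine halts, and let $\alpha$ be an action on a finite set $I$ with few failing points. We define an assignment on $I\times\{0,1\}$. Every permutation is a product of two permutations of order at most two, so write $\alpha(x)=\alpha'\alpha''$ in this way. Let $x'$ send $(i,y)$ to $(\alpha'i,1-y)$, and let $x''$ send it to $(\alpha''i,1-y)$. Then $\tilde\omega$ sends $(i,y)$ to $(\alpha(\omega)i,y)$.

The pairs $\{i,\alpha(\omega)i\}$ with $\alpha(\omega)i\ne i$ form disjoint cycles and single edges, so they split into three matchings. Let $\tau_{\omega,j}$ send $(i,y)$ to $(i',y)$ if $\{i,i'\}$ is in the $j$th matching, and to $(i,1-y)$ if that matching does not cover $i$. All letters now act as involutions without fixed points. If $\alpha(\omega)$ moves $i$, then some $\tau_{\omega,j}\tilde\omega$ fixes $(i,y)$. Hence $(i,y)$ is good whenever $i$ does not fail, and $\mathcal T$ is solvable.

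Conversely, take any assignment with a fraction $\epsilon$ of bad points, and define an action by $\alpha(x)=\sigma(x'x'')$. No letter fixes a good point, so the set of words that fix it is not $\mathcal U$ and must satisfy the three conditions. By the first condition, $\sigma(x''x')$ agrees with $\alpha(x)^{-1}$ at every good point. Therefore $\sigma(\tilde\omega)$ and $\alpha(\omega)$ differ on at most a fraction $|\omega|\epsilon$ of the points, where $|\omega|$ is the length of $\omega$.

Let $i$ be a good point at which they agree for all $\omega\in\mathcal W$, and let $\mathcal W_0\in\mathcal D$ be the corresponding set. Every $\omega\in\mathcal W_0$ fixes $i$. If some $\omega\notin\mathcal W_0$ fixed $i$, then by the third condition some $\tau_{\omega,j}$ would fix $i$, which is impossible. So $i$ does not fail, and the fraction of failing points is at most $\epsilon(1+\sum_\omega|\omega|)$. If the machine does not halt, we conclude that
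\begin{align}
\delta(\mathcal T)\ge\lambda=\frac{\lambda_0}{1+\sum_{\omega\in\mathcal W}|\omega|}.
\end{align}

\end{document}
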